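\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\mat}{mat}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ex}{ex}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\title{The Loebl--Koml\'os--S\'os conjecture\\ for large trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Loebl--Koml\'os--S\'os conjecture asserts that a graph contains every tree with $k$ edges as soon as half of its vertices have degree at least~$k$. We prove this for all $k$ above an absolute constant, with no restriction on the order of the graph or the shape of the tree. The conjecture was previously known for large dense graphs, and in an approximate form for general graphs.
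\end{abstract}

\section{Introduction}

Which conditions on the degrees of a graph force it to contain all trees with $k$ edges? A greedy argument shows that minimum degree $k$ is enough. The following conjecture replaces the minimum by the median.

\begin{conjecture}[Loebl, Koml\'os, S\'os~\cite{EFLS}]\label{conj}
If at least half of the vertices of a graph $G$ have degree at least $k$, then $G$ contains every tree with at most $k$ edges.
\end{conjecture}

We prove the conjecture for all but finitely many values of $k$.

\begin{theorem}\label{main}
There is a $k_0\in\mathbb N$ such that the following holds for all $k\ge k_0$ and all $n\ge1$. If at least $n/2$ vertices of an $n$-vertex graph $G$ have degree at least $k$, then $G$ contains every tree with at most $k$ edges.
\end{theorem}

For $k=n/2$ and large $n$, the conjecture was proved approximately by Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} and exactly by Zhao~\cite{Zhao}. Piguet and Stein~\cite{PS} treated the dense case, in which $k\ge qn$ for a fixed $q>0$ and $n$ is large, asking for degree $(1+\eta)k$ in place of $k$. Their theorem has since been improved in two directions. Hladk\'y and Piguet~\cite{HP}, and independently Cooley~\cite{Cooley}, removed the factor $1+\eta$ and kept the density assumption. Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi~\cite{sparse} removed the density assumption and kept the factor $1+\eta$. Theorem~\ref{main} removes both. It contains all of these results, and its proof uses none of them.

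The conjecture is also known for paths~\cite{BLW} and for trees of diameter at most five~\cite{diam5}. Approximate results under related degree conditions, for dense graphs or for trees of bounded degree, appear in~\cite{DPRS,KPR,Pok}.

\medskip

There is little room in the hypothesis. Stars show that degree $k$ is needed. For odd $k$, join a clique of order $(k-1)/2$ completely to an independent set of order $(k+3)/2$. A proportion $\frac12-\frac1{k+1}$ of the vertices have degree $k$. The graph has no perfect matching, and hence no path with $k$ edges (see~\cite{PS,Zhao}).

The corresponding statement for the average degree is the Erd\H os--S\'os conjecture. It was proved in 2026 by a counting argument found by GPT-6 Astra; see~\cite{RS,Wood}. A graph as in Theorem~\ref{main} may have average degree far below $k$, and our method is a different one.

\medskip

Our proof owes several ideas to earlier work. We cut the tree into seeds and small subtrees as in~\cite{AKS,PS,HP}. Parts (ii) and (iii) of Lemma~\ref{embed}, including the order of embedding in (iii), are modelled on the two cases of Piguet and Stein, and the count in Section~\ref{case1} adapts theirs. Separating vertices of huge degree by a gap in the degree sequence, and placing seeds on them, is taken from~\cite{sparse}, which builds on work of Ajtai, Koml\'os, Simonovits and Szemer\'edi. The stability approach, the separate treatment of locally unbalanced trees, and the way of embedding trees with few leaves follow~\cite{Zhao,HP}.

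There are two main differences. First, in place of the sparse decomposition of~\cite{sparse} we use tree-indexed random walks guided by fractional matchings. Related walks occur in~\cite{CKLL,CK,JS}. We make them injective by a reweighting akin to that used for online matchings in~\cite{BSVW}. Second, we choose a counterexample that is minimal subject to a concave weighting of the vertices of small degree. This lets us finish the exact argument around a single extremal piece of the graph, however large the graph is.

\medskip

Section~\ref{prelim} collects the tools, and Section~\ref{proof} contains the proof of Theorem~\ref{main}. Section~\ref{last} comments on Ramsey numbers and on what is left open.

\section{Preliminaries}\label{prelim}

After fixing notation, we give a consequence of the regularity lemma, two facts on fractional matchings, and a rounding lemma.

\subsection{Notation}

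Throughout, $t:=k/2$. We write $d(v)$ for the degree of $v$, and $d_X(v)$ for its number of neighbours in $X$. For a tree $F$, let $\lambda(F)\le\kappa(F)$ be the sizes of its colour classes. A \emph{pendant subtree} is a component of $F-e$ for some edge $e$, rooted at its end of $e$.

Suppose we are embedding a tree with $k$ edges, and the neighbour of a leaf is mapped to a vertex of degree at least $k$. Then the leaf can be embedded greedily after everything else. Leaves that we treat in this way are called \emph{postponed}.

All objects depend on $k$, which tends to infinity, and we pass to subsequences freely. Thus a bounded non-negative quantity may be assumed to be $o(1)$ or $\Omega(1)$. \emph{Almost all} vertices of an $n$-vertex graph means all but $o(n)$. \emph{Nearly all} vertices of a set of size $O(k)$ means all but $o(k)$. Error terms in such statements are uniform over the vertices. We omit roundings that do not matter.

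Two sets of size $O(k)$, not necessarily disjoint, are \emph{nearly complete} to each other if all but $o(k^2)$ of the pairs between them are edges. They are \emph{well joined} if each vertex of either set is adjacent to nearly all of the other. Discarding $o(k)$ vertices turns the first property into the second.

A pair $(Z,K)$ of disjoint vertex sets \emph{covers} an edge if the edge has an end in $Z$ or both ends in $K$. Its \emph{size} is $2|Z|+|K|$. Let $N$ be a set of at most $k$ vertices. The pair is a \emph{near-cover} of $N$ if it covers all but $o(k^2)$ of the edges meeting $N$. In that case nearly all $w\in N\sm Z$ are \emph{typical}: all but $o(k)$ neighbours of $w$ lie in $Z\cup K$, and they even lie in $Z$ if $w\notin K$.

\begin{lemma}\label{bip}
A bipartite graph with sides $P,P'$ and more than $a|P|+b|P'|$ edges contains every tree whose colour classes have sizes at most $b$ and $a$, with the former class in $P$.
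\end{lemma}
\begin{proof}
Repeatedly delete vertices of $P$ of degree at most $a$ and vertices of $P'$ of degree at most $b$. Some edges remain, and we embed greedily.
\end{proof}

\subsection{Regularity}

A pair of disjoint vertex sets is \emph{$\delta$-regular} if passing to subsets of relative size at least $\delta$ changes its edge density by less than $\delta$. We use Szemer\'edi's regularity lemma~\cite{Sze,KS} in the following form. For each $\delta>0$ there is an $M$ such that every large graph $J$, with a given set $N\subseteq V(J)$, has disjoint vertex sets of equal size (\emph{clusters}) with these properties. Their number is between $1/\delta$ and $M$. They contain all but $\delta|V(J)|$ vertices. Each lies inside or outside $N$. All but a $\delta$-fraction of their pairs are $\delta$-regular.

\begin{lemma}\label{reg}
Fix $\eps>0$. Let $J$ be a graph on $O(k)$ vertices, and let $N\subseteq V(J)$ meet all its edges. Then there is a $\nu\ge0$ such that
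\begin{enumerate}[(a)]
\item some pair of size at most $2\nu+\eps k$ covers all but $\eps k^2$ edges of $J$, and
\item any rooted trees of order $o(k)$ with $\sum\kappa(F)\le\nu$ can be embedded disjointly in $J$ with their roots in $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Add isolated vertices so that $|V(J)|\ge k$. Apply the regularity lemma with a small constant $\delta$, obtaining clusters of size $s$. Join two clusters if they form a $\delta$-regular pair of density at least $\delta^{1/4}$. Like every graph, this cluster graph has a fractional matching and a fractional vertex cover of the same value $\tau$, both with weights in $\{0,\frac12,1\}$. The clusters of weight $1$ and $\frac12$ in the cover give a pair of size $2\tau s$ that covers all but $\eps k^2$ edges.

By halving the clusters we turn the matching into $2\tau$ disjoint pairs of sets of size $s/2$, each with a side in $N$. Suppose that both sides of a pair have at least $\sqrt\delta s$ unused vertices. Then all but $\delta s$ vertices of each side have more than $2\delta s$ unused neighbours in the other. Using only such vertices, we can embed a tree of order at most $\delta s$ greedily, with its root in $N$. So $\nu:=\tau s(1-2\sqrt\delta)$ works.
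\end{proof}

\subsection{The matching}

Let $\omega=\omega(k)\to\infty$. From now on, a \emph{fractional matching} of a graph $\Gamma$ is a function $x:E(\Gamma)\to[0,\omega/k]$ such that $x(w):=\sum_{e\ni w}x(e)\le1$ for every vertex~$w$. We call $w$ \emph{saturated} if $x(w)=1$. For a set $N$ of at most $k$ vertices, put
\[
\mat(N):=\max_x\sum_{e\cap N\ne\emptyset}x(e),\qquad \cov(N):=\max_x\sum_{w\in N}x(w).
\]
Clearly $\mat(N)\le\cov(N)\le k$.

\begin{lemma}\label{match}
\begin{enumerate}[(a)]
\item The set $N$ has a near-cover in $\Gamma$ of size at most $2\mat(N)$.
\item If all vertices of $N'\subseteq N$ have degree at least $d$ in $\Gamma$, and $x$ is a fractional matching, then
\[
\cov(N)\ge\min\Big\{d-k/\omega,\ |N'|+\sum_{w\in N\sm N'}x(w)\Big\}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Take the bipartite double cover of the edges meeting $N$. Give its vertices capacity $1$ and its edges capacity $\omega/k$. The maximum flow from one side to the other is $2\mat(N)$. A minimum cut consists of two vertex sets $Z',Z''$, one on each side, with $|Z'|+|Z''|\le2\mat(N)$, and of at most $2k^2/\omega$ edges. Take $Z:=Z'\cap Z''$ and $K:=Z'\triangle Z''$. This pair covers every edge at $N$ neither of whose copies is in the cut.

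(b) Restrict $x$ to the edges inside $N$, and increase their weights as far as possible. Call the result $x_1$. Now restore the weights $x(e)$ of the edges leaving $N$, reducing them only as much as is needed to keep the total at each vertex at most $1$. Finally increase the weights of the edges leaving $N$ as far as possible. The result $x_2$ satisfies $x_2(w)\ge x(w)$ on $N$. So we are done if it saturates $N'$.

Otherwise let $w\in N'$ be unsaturated. At least $d-k/\omega$ edges at $w$ have weight below $\omega/k$. The other end of such an edge either lies in $N$ and is saturated by $x_1$, or lies outside $N$ and is saturated by $x_2$. Hence
\[
d-k/\omega\le\sum_{u\in N}x_1(u)+\sum_{u\notin N}x_2(u)=\sum_{u\in N}x_2(u).\qedhere
\]
\end{proof}

\subsection{Rounding}

Let $\pi$ be a probability distribution on the sequences of some fixed length over a finite set. It \emph{involves} an element if that element occurs in a sequence of its support. Its \emph{cost} is the maximum, over all elements $z$, of the expected number of entries equal to $z$.

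\begin{lemma}\label{round}
Fix $\delta>0$, and let $M=(\log k)^{O(1)}$. Let $\mathcal P$ be a finite family of such distributions, of lengths at most $M$, such that
\begin{enumerate}[(a)]
\item given any initial segment, the next entry takes each value with probability at most $M/k$, and
\item each member involves at most $k^M$ elements, and each element is involved in at most $k^M$ members.
\end{enumerate}
In successive rounds, a fixed rule names a member of $\mathcal P$, depending on our earlier selections, and we select a sequence from its support. Suppose the named members always have total length at most $2k$ and total cost at most $1-\delta$. Then we can make the selections so that all entries are distinct.
\end{lemma}
\begin{proof}
A \emph{state} $\sigma$ is a member of $\mathcal P$ together with an initial segment of positive probability. Let $p_\sigma$ be the distribution of the next entry, and let $\sigma u$ be $\sigma$ extended by $u$. Let $f_z(\sigma)$ be the expected number of further entries equal to $z$. Then $f_z\le M^2/k$, and
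\begin{equation}\label{rec}
f_z(\sigma)=p_\sigma(z)+\sum_up_\sigma(u)f_z(\sigma u).
\end{equation}

We select entries one at a time. Start with $\ell_0\equiv0$ and $a_0\equiv1$. In step $i$, with current state $\sigma_i$, put $p_i:=p_{\sigma_i}$ and $b_i:=\sum_up_i(u)a_{i-1}(u)$. Select $u_i=u$ with probability $p_i(u)a_{i-1}(u)/b_i$. Then set
\[
\ell_i(u):=\ell_{i-1}(u)+\frac{p_i(u)}{b_i},\qquad
a_i(u):=\frac{\mathbf 1[u\notin\{u_1,\dots,u_i\}]}{1-\ell_i(u)}.
\]
No element is selected twice. An unselected $u$ survives step $i$ with probability $(1-\ell_i(u))/(1-\ell_{i-1}(u))$, so $a_i(u)$ is a martingale. For all states $\sigma$ and elements $z$ we follow the martingales
\begin{gather*}
\sum_up_\sigma(u)a_i(u),\qquad k\sum_up_\sigma(u)f_z(\sigma u)a_i(u),\\
\sum_{j\le i}\big(f_z(\sigma_ju_j)-\mathbb E[f_z(\sigma_ju_j)\mid u_1,\dots,u_{j-1}]\big).
\end{gather*}
We abort when one of them differs from its initial value by more than $\eps:=k^{-1/4}$.

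Suppose we have not aborted by step $i$. The first two kinds of martingale show that $|b_j-1|\le\eps$, and that the conditional expectation above is within $O(\eps M^2/k)$ of $\sum_up_j(u)f_z(\sigma_ju)$. So \eqref{rec} and the third kind give
\[
\sum_{j\le i}p_j(z)\le\sum_{j\le i}\big(f_z(\sigma_j)-f_z(\sigma_ju_j)\big)+o(1)\le1-\delta+o(1),
\]
because the middle sum telescopes within each round. Thus $\ell_{i+1}\le1-\delta/2$. The next step is therefore well defined, and changes each martingale by $O(M^3/k)$.

Each martingale stays constant until the rule names a member that involves an element of the support of $p_\sigma$ (for the first two kinds) or involves $z$ (for the third). Say that it \emph{wakes} at that time. We ignore martingales that are identically zero. By (b), at most $\exp((\log k)^{O(1)})$ martingales wake in any run. Conditional on the history until it wakes, a martingale makes us abort with probability at most $2\exp(-\Omega(k^{1/2}/M^6))$, by Azuma's inequality. So the probability of aborting is $o(1)$.
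\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

We outline the argument in Section~\ref{overview}. The graph and the tree are prepared in Sections~\ref{prep} and~\ref{part}, where the proof splits into three cases. Sections~\ref{clean} and~\ref{emblem} provide the embedding tools, and the remaining subsections treat the cases.

\subsection{Overview}\label{overview}

We cut the tree $T$ into $o(k)$ \emph{seeds} and subtrees of polylogarithmic order, called \emph{shrubs}. Suppose that a seed is mapped to $v$. A fractional matching at the neighbourhood of $v$ defines a random copy of each shrub hanging from this seed. The larger the matching, the smaller the cost of this copy. By Lemma~\ref{round}, we can embed $T$ whenever the costs add up to less than $1-\Omega(1)$.

In Case~1 many shrubs have colour classes of quite different sizes. Postponing leaves then saves enough, and a flow argument finds suitable matchings.

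In the other cases, the matchings are large enough unless $G$ contains a \emph{block}. This is a nearly isolated set of about $k$ vertices, of which about half or more have degree $k$. We embed most of $T$ in the block. If the block is slightly too small, then the minimality of $G$ supplies edges that leave it, and we move parts of $T$ outside along them. Case~2 does this for trees with few leaves, and Case~3 for trees with many leaves.

\subsection{Preparations}\label{prep}

Suppose that Conjecture~\ref{conj} fails for infinitely many $k$. For each of them, fix a tree $T$ with exactly $k$ edges for which it fails. In Section~\ref{part} we choose constants $0<\eta\le10^{-4}$ and $\theta\in\{\eta,1-\eta,1\}$, depending only on these trees. Put
\[
g(0):=0,\qquad g(d):=\min\big\{1,\ \theta+\eta^{-1}\sqrt{d/k}\big\}\quad(d>0).
\]
This function is concave and non-decreasing. For a vertex set $L$ of a graph, let
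\[
\Psi(L):=|L|-\sum_{w\notin L}g(d_L(w)).
\]
Since $g\le1$, there is a graph $G\not\supseteq T$ with a non-empty set $L$ of vertices of degree at least $k$ such that $\Psi(L)\ge0$. Choose such a $G$ with as few edges as possible and without isolated vertices. Let $n:=|V(G)|$ and $S:=V(G)\sm L$.

By minimality, $S$ is independent. Moving a vertex from $S$ to $L$ therefore increases $\Psi$, so we may assume that $L$ contains all vertices of degree at least $k$. Deleting an edge does not decrease $\Psi$, so
\begin{equation}\label{exact}
\text{every edge has an end of degree exactly }k.
\end{equation}
In particular $e(G)\le kn$. Also $\theta|S|\le|L|$, and so $|L|=\Omega(n)$.

Every $Z\subseteq L$ satisfies
\begin{equation}\label{min}
\sum_{s\in S}\big(g(d(s))-g(d_{L\sm Z}(s))\big)\le|Z|+\sum_{z\in Z}g(d_{L\sm Z}(z))\le2|Z|.
\end{equation}
This is trivial if $Z$ has no neighbour in $S$. Otherwise the edges meeting $L\sm Z$ form a smaller graph. Then $\Psi(L\sm Z)\le0\le\Psi(L)$, which is \eqref{min}.

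\medskip

Suppose for the moment that $\theta<1$, and put $\beta:=(1-\theta)^2\eta^2\ge\eta^4$. Call $s\in S$ \emph{low} if $d(s)<\beta k$, that is, if $g(d(s))<1$. For $1\le d<\beta k$ we have $g(d)-g(d-1)\ge1/(2\eta\sqrt{dk})$. So \eqref{min} with $|Z|=1$ shows, for $0<\eps\le\sqrt\beta$, that
\begin{equation}\label{low}
\text{each vertex has at most $\eps k$ neighbours of degree less than $\eps^2k$.}
\end{equation}
Let $G^\circ$ be $G$ without its low vertices. It has minimum degree at least $\beta k$, and the vertices of $L$ have degree at least $(1-\eta)k$ in it. We shall use the following fact for subgraphs $J$ of $G^\circ$.
\begin{equation}\label{core}
\parbox{.85\textwidth}{If $\sum_{v\in V(J)}\max\{0,\beta k-d_J(v)\}=o(k^2)$, then deleting $o(k)$ vertices from $J$ leaves a graph, possibly empty, with all degrees at least $2\eta^5k$.}
\end{equation}
Indeed, repeatedly delete vertices of current degree less than $\beta k/4$. The deleted set $D$ has degree sum at most $\beta k|D|/2$ in $J$. Hence $\beta k|D|/2=o(k^2)$.

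\medskip

For every $\theta$, we now separate the vertices of huge degree. Let $\alpha_k(j)kn$ be the number of edges at vertices of degree greater than $jk$. We may assume that $\alpha_k(j)$ converges for each integer $j\ge1$. These limits decrease to some $\alpha$ as $j\to\infty$. Choose integers $\omega\to\infty$ with $\omega\le\log k$, growing so slowly that $\alpha_k(\omega^{20})\to\alpha$. Put
\[
H:=\{v:d(v)>\omega k\},\qquad H^*:=\{v:d(v)>\omega^{20}k\},\qquad\Gamma:=G-H,
\]
and write $h(v):=d_H(v)$. By \eqref{exact}, we have $|H|\le n/\omega$ and $|H^*|\le n/\omega^{20}$, and there are no edges between $H$ and $S$. A set of $o(n)$ vertices outside $H^*$ meets at most $(\alpha_k(j)-\alpha+o(1))kn$ edges, for each fixed $j$. Hence
\begin{equation}\label{ui}
\text{any $o(n)$ vertices outside $H^*$ meet only $o(kn)$ edges.}
\end{equation}

For each vertex $v$ fix a set $N_v$ of $\min\{d(v),k\}$ neighbours. For $v\notin H$, write $\mat(v)$ and $\cov(v)$ for $\mat(N_v\sm H)$ and $\cov(N_v\sm H)$, both taken in $\Gamma$.

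\subsection{Partitioning the tree}\label{part}

Let $m:=\lceil\log^6k\rceil$, and root $T$. Repeatedly choose a lowest vertex whose current subtree has more than $m$ vertices, call it a \emph{seed}, and cut this subtree off. Make the root a seed too. This gives $O(k/m)$ seeds, and their removal leaves components of order at most $m$. A component is an \emph{end} component if it contains no parent of a seed, and is \emph{internal} otherwise.

Name the colour classes $A$ and $B$ of $T$ so that the end components hanging from $B$ have at most as many vertices as those hanging from $A$. In each internal component, turn the neighbours of seeds from $B$ into seeds. These new seeds lie in $A$, and there are $O(k/m)$ of them.

The components left after removing all seeds are the \emph{shrubs}. Each is rooted at its top vertex. The seeds adjacent to a shrub all lie in the same colour class, and accordingly we speak of $A$-shrubs and $B$-shrubs. Moreover,
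\begin{equation}\label{fine}
\parbox{.85\textwidth}{all $B$-shrubs are end shrubs, and their total order is at most that of the end $A$-shrubs.}
\end{equation}
Let $\ex(F)$ be the number of seeds whose parent lies in the shrub $F$. Then $\sum_F\ex(F)=o(k)$. Each non-leaf has a child, so either colour class of $F$ contains at most $\lambda(F)+\ex(F)$ non-leaves of $T$.

We may assume that one of the following holds, for some constant $0<c<1$.
\begin{enumerate}[\bf {Case} 1.]
\item $\sum_F(\kappa(F)-\lambda(F))\ge ck$. We set $\theta:=1$.
\item This sum is $o(k)$, and $T$ has $o(k)$ leaves. We set $\theta:=1-\eta$.
\item This sum is $o(k)$, and $T$ has at least $ck$ leaves. We set $\theta:=\eta$.
\end{enumerate}
In Case~3, consider a centroid of $T$, that is, a vertex whose removal leaves components of order at most $(k+1)/2$. We choose $c$ so small that the largest of these components has order either $o(k)$ or at least $ck$. In all cases $\eta:=c/10^4$.

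The \emph{weight} of a shrub $F$ and the \emph{capacity} of a vertex $v\notin H$ are
\[
\begin{array}{lll}
\wt(F):=\max\{2\lambda(F),\kappa(F)\}+2\ex(F),&\capa(v):=\cov(v)&\text{in Case 1},\\[2pt]
\wt(F):=2\kappa(F),&\capa(v):=2\mat(v)&\text{otherwise}.
\end{array}
\]
There is one exception. In Case~1 all seeds will be mapped to $L$, so there we postpone the shrubs that consist of a single leaf of $T$, and give them weight $0$. All other shrubs have weight at least $2$. The total weight of any family of shrubs exceeds its total order by at most $o(k)$.

\subsection{Random copies of shrubs}\label{clean}

Suppose we wish to map the seeds from $A$ and $B$ into given vertex sets $V_A$ and $V_B$. We first clean these sets. An \emph{arc} is an ordered pair $(w,u)$ of adjacent vertices of $\Gamma$, with \emph{tail} $w$ and \emph{head} $u$. Its \emph{type} is $LL$, $LS$ or $SL$, according to where its ends lie. Let $\gamma:=\omega^{-5}$. For $i\in\{A,B\}$, start with the set $D_i$ of all arcs, and apply the following rules as long as possible.
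\begin{enumerate}[(R1)]
\item If $w$ has fewer than $\gamma k$ neighbours in $V_i$, delete from $D_i$ all arcs with tail~$w$.
\item If a vertex is the tail of fewer than $\gamma k$ arcs of $D_i$ of some type, delete these arcs from $D_i$. Do the same for heads.
\item Delete $v\in V_i\sm H$ from $V_i$ once $D_i$ has lost more than $k^2/\omega^2$ arcs with tail in $N_v$.
\end{enumerate}
In applications, further vertices are deleted from $V_i$ during this process. Regardless of these deletions,
\begin{equation}\label{loss}
\text{(R2) deletes at most $6\gamma kn$ arcs, and (R3) at most $7n/\omega^2$ vertices,}
\end{equation}
for each $i$. The first bound is clear. For the second, count the pairs consisting of a deleted arc and a neighbour of its tail that lies in $V_i$ at the time of the deletion. Rule (R1) accounts for at most $n\cdot\omega k\cdot\gamma k$ pairs, and (R2) for at most $6\gamma kn\cdot\omega k$. Each vertex deleted by (R3) is in more than $k^2/\omega^2$ pairs.

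\medskip

Assume that the cleaning is finished. Let $v\in V_i$, and let $F$ be an $i$-shrub. Let $y:D_i\to[0,2\omega/k]$ be a weighting of total weight $\mu=\Omega(k)$ in which each vertex meets weight at most $2$. Suppose that the tails of its arcs of positive weight lie among at most $\omega^{10}k$ neighbours of $v$.

For each type $\tau$, let $y_\tau$ be the restriction of $y$ to that type. Obtain $\tilde y_\tau$ by adding $1/(\omega^2mk)$ on every arc of $D_i$ of type $\tau$. Superscripts $+$ and $-$ denote the weight leaving and entering a vertex. Thus $\tilde y^\pm_\tau\le y^\pm_\tau+1/(\omega m)$.

We define a random homomorphism from $F$ to $\Gamma$. Choose a type $\tau$ and the image $w$ of the root with probability $y_\tau^+(w)/\mu$. Then proceed downwards. From even depth, follow an arc forwards, and from odd depth, follow an arc backwards. Each time, choose the arc with probability proportional to $\tilde y_\tau$. By (R2), every choice takes each value with probability $O(\omega^8m/k)$.

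A forward step carries the measure $\tilde y^+_\tau$ to $\tilde y^-_\tau$, and a backward step carries it back. So, by induction on the depth,
\begin{equation}\label{walk}
\mathbb P(\text{the type is $\tau$ and a given vertex is mapped to $z$})\le\frac{y_\tau^\pm(z)+1/(\omega m)}\mu,
\end{equation}
with $+$ at even and $-$ at odd depth. Parents of seeds have even depth in $F$. By (R1), their images have at least $\gamma k$ neighbours in $V_i$.

\medskip

We now choose $y$, and call the resulting distribution $\pi(v,F)$. Let $v\in V_i\sm H$ with $\capa(v)=\Omega(k)$. Let $x$ be a fractional matching that attains the capacity and is supported on edges meeting $N_v$.

In Cases~2 and~3, replace each edge $e$ by one arc of weight $2x(e)$ with tail in~$N_v$.

In Case~1, replace an edge $e$ with just one end in $N_v$ by the arc of weight $x(e)$ starting there. Replace an edge inside $N_v$ by one arc of weight $2x(e)$, directed so that the smaller colour class of $F$ is assigned to an end in $L$. In this case we also postpone the leaves whose parent is mapped to $L$, which depends only on the type. To keep the length of the sequence fixed, a postponed leaf is represented by a uniformly random one of $k^2$ dummy elements private to $\pi(v,F)$.

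In all cases we drop the arcs outside $D_i$. By (R3), the remaining weight is $\mu=\capa(v)-o(k)$. Sum \eqref{walk} over the types and the non-postponed vertices. Each edge $e$ at $z$ contributes at most $\wt(F)x(e)/\mu$. Hence
\begin{equation}\label{cost}
\pi(v,F)\text{ has cost at most }(1+o(1))\frac{\wt(F)}{\capa(v)}+o\Big(\frac{|F|}k\Big).
\end{equation}

The \emph{standard procedure} embeds seeds and shrubs one at a time, each after its parent, by means of Lemma~\ref{round}. For a shrub $F$ whose parent was mapped to $v$, we name $\pi(v,F)$. For a seed from class $i$ whose parent was mapped to $u$, we name the uniform distribution on a fixed set of $\min\{k,d_{V_i}(u)\}$ neighbours of $u$ in $V_i$. The root is treated as the child of a fixed vertex of the other set.

We shall always have $d_{V_i}(u)\ge\gamma k$. So the $O(k/m)$ seeds have total cost $O(\omega^5/m)=o(1)$. Conditions (a) and (b) of Lemma~\ref{round} hold, since shrubs have at most $m$ vertices and the vertices of $\Gamma$ have degree at most $\omega k$ in $G$. Thus the procedure succeeds if the total cost is at most $1-\Omega(1)$.

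\subsection{Embedding lemmas for trees}\label{emblem}

Since $T\not\subseteq G$, the standard procedure rules out several structures in $G$.

\begin{lemma}\label{embed}
There are no sets $V_A,V_B\subseteq V(\Gamma)$, disjoint or not, joined by $\Omega(kn)$ edges and such that one of the following holds for all $a\in V_A$ and $b\in V_B$.
\begin{enumerate}[(i)]
\item We are in Case~2 or~3, $\capa(a)\ge k+\Omega(k)$, and $\capa(b)\ge k-o(k)$.
\item We are in Case~1, $a,b\in L$, and $\cov(a),\cov(b)\ge k-o(k)$.
\item We are in Case~1, $a,b\in L$, $\mat(a)\ge k-o(k)$, and $\cov(b)\ge0.6k-o(k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose such sets are joined by at least $3c_0kn$ edges, with $c_0>0$ constant. Clean them, and also delete from either set any vertex with fewer than $c_0k$ neighbours in the other. By \eqref{loss}, we lose at most $(2c_0+o(1))kn$ of the edges. So the sets remain non-empty.

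In (i), the shrubs have total weight at most $k+o(k)$. By \eqref{fine}, the $B$-shrubs account for at most $t+o(k)$ of it. By \eqref{cost} the total cost is $1-\Omega(1)$, and so $T\subseteq G$.

For (ii) and (iii), let $\delta:=cc_0/100$. List the shrubs by increasing ratio $\lambda(F)/|F|$. Take the shortest initial part of the list with total order at least $\delta k$, and let $\rho$ be the ratio of its last member. We dissolve these shrubs: their leaves of $T$ are postponed, and their other vertices become seeds. There are at most $2\rho\delta k+o(k)$ new seeds, and each has a seed as its parent. Their total cost is therefore at most $\rho c/50+o(1)$. The dissolved shrubs have the largest values of $(\kappa(F)-\lambda(F))/|F|$, so at least $c\delta k-o(k)$ leaves have been postponed.

Each remaining shrub satisfies
\[
|F|-\wt(F)+2\ex(F)\ge\min\{\lambda(F),\kappa(F)-\lambda(F)\}\ge\rho(\kappa(F)-\lambda(F)).
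\]
Put $s:=\delta+\rho c/2=\Omega(1)$. Then the remaining shrubs have total weight at most $(1-s+o(1))k$, and the seeds cost at most $s/25+o(1)$. This settles (ii).

In (iii) we first leave out the end $A$-shrubs. Let $w_A$ be the weight of the other $A$-shrubs, and $w_B$ that of the $B$-shrubs. By \eqref{fine}, $w_A+2w_B\le k+o(k)$. Up to $o(1)$, the cost of these shrubs is at most
\[
\frac{w_A}k+\frac{w_B}{0.6k}=\frac23\cdot\frac{w_A+2w_B}k+\frac13\cdot\frac{w_A+w_B}k\le1-\frac s3+o(1).
\]
So the standard procedure embeds them together with all seeds.

Now add the end $A$-shrubs one at a time. Let $F$ hang from a seed mapped to $a$, and let $U$ be the set of used vertices. Because of the postponed leaves, $|U|\le k-\Omega(k)$. In a fractional matching attaining $\mat(a)$, the edges that meet $N_a$ and avoid $U$ thus have weight $\Omega(k)$. Direct them away from $N_a$, and drop the arcs outside $D_A$. This gives a weighting $y$ with $\mu=\Omega(k)$. By \eqref{walk}, the random homomorphism of $F$ meets $U$ with probability at most $3mk/(\omega m\mu)=o(1)$. It also is injective with probability $1-o(1)$. So $F$ can be added, and $T\subseteq G$.
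\end{proof}

\begin{lemma}\label{huge}
The vertices $v\in L\sm H$ with $\capa(v)+2h(v)\ge0.55k$ send $o(kn)$ edges to $H$. In Case~2, only $o(kn)$ edges meet $H$ at all.
\end{lemma}
\begin{proof}
Otherwise $\Omega(n)$ of the vertices in question have $h(v)\ge4\eps k$, for some constant $0<\eps<10^{-3}$. By Lemma~\ref{bip} with $a=0.55k$ and $b=k$, at most $20|H|=o(n)$ vertices have $h(v)\ge0.6k$. By \eqref{ui}, almost all vertices have $o(k)$ neighbours in $H\sm H^*$. So we can find a number $h_0\ge2\eps k$ and a set $V_B$ of $\Omega(n)$ of our vertices, each satisfying
\[
h_0\le d_{H^*}(v)\le h(v)\le\min\{h_0+\eps k,\ 0.6k\}.
\]

Put $V_A:=H^*$, and clean with two additional rules. Delete a vertex from $V_A$ if it has fewer than $\omega^{10}k$ neighbours in $V_B$. Delete a vertex from $V_B$ if it has lost more than $k/\omega$ neighbours in $V_A$, or if it is no longer the tail of an arc of $D_A$. At most $\omega^{11}|H^*|=o(n)$ vertices lose that many neighbours while they are in $V_B$. Any other vertex of $V_B$ is unaffected by (R1) for $i=A$, and can stop being a tail only if (R2) deletes $0.4k$ of its arcs. By \eqref{loss}, the set $V_B$ loses only $o(n)$ vertices. So both sets remain non-empty.

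For $a\in V_A$, take $\omega^{10}k$ neighbours in $V_B$, and give weight $1/(\omega k)$ to each arc of $D_A$ that starts at one of them. Then $\mu\ge\omega^4k$. By \eqref{walk}, the resulting distribution $\pi(a,F)$ has cost $o(|F|/k)$.

Set aside $h_0-\eps k$ of the $B$-shrubs of positive weight, or all of them if there are fewer. In Case~2 this takes all $B$-shrubs, since each contains a leaf of $T$. If some of positive weight remain, then their total weight is at most
\[
t+o(k)-2(h_0-\eps k)\le\capa(b)-0.04k\qquad\text{for all }b\in V_B.
\]
So their total cost is $1-\Omega(1)$. Turn the roots of the shrubs set aside into seeds. These lie in $A$, and the subtrees below them become end $A$-shrubs.

Run the standard procedure, treating the new seeds and their shrubs last. Seeds from $A$ are not selected through Lemma~\ref{round}. Instead, each is mapped to an unused neighbour in $V_A$ of the image of its parent. There are at least $\gamma k$ candidates for each of the $O(k/m)$ old seeds, and at least $h_0-k/\omega$ for each new one. Nothing else is mapped to $H$, so this is always possible. Hence $T\subseteq G$, a contradiction.
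\end{proof}

In particular, only $o(n)$ vertices have $h(v)\ge0.3k$. By \eqref{ui},
\begin{equation}\label{seven}
\text{for almost all $v$, nearly all of $N_v\cap L\sm H$ have degree at least $0.7k$ in $\Gamma$.}
\end{equation}

\subsection{The embedding in Case 1}\label{case1}

Here $\theta=1$, so $|L|\ge|S|$. Let $x$ be a fractional matching of maximum weight on the edges between $S$ and $L$, and put $\Delta:=\sum_{s\in S}(1-x(s))$. The max-flow min-cut theorem gives partitions $S=S_0\cup S_1$ and $L=L_0\cup L_1$ with the following properties. All of $S_1\cup L_0$ is saturated, the edges between $S_1$ and $L_0$ have weight $0$, and those between $S_0$ and $L_1$ have weight $\omega/k$. Consequently
\begin{equation}\label{cut}
e(S_0,L_1)=o(kn),\qquad\Delta\le|S_0|-|L_0|\le|L_1|-|S_1|.
\end{equation}

Call $v\in L\sm H$ \emph{bad} if $\sum(1-x(s))>0.4k$, where $s$ ranges over the vertices of $N_v\cap S$ of degree less than $0.6k$. Call it \emph{good} otherwise. By double counting there are at most $1.5\Delta$ bad vertices. By \eqref{exact}, each has fewer than $0.6k$ neighbours in $L$. So
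\begin{equation}\label{bad}
\text{the bad vertices send at most $0.9k\Delta$ edges to $L$.}
\end{equation}
By Lemma~\ref{match}(b) and \eqref{seven}, almost all good $v$ have $\cov(v)\ge0.6k-h(v)-o(k)$. Lemma~\ref{huge} then shows that
\begin{equation}\label{good}
\text{almost all good $v$ have $h(v)=o(k)$ and $\cov(v)\ge0.6k-o(k)$.}
\end{equation}

Put $L^*:=L$ if $\Delta=o(n)$, and $L^*:=L_1$ if $\Delta=\Omega(n)$. Either way, almost all $v\in L^*$ satisfy $\sum_{s\in N_v\cap S}(1-x(s))=o(k)$. So almost all of them are good, and have degree at least $k-o(k)$ in $\Gamma$. The vertices of $L\sm L^*$ are saturated. By \eqref{ui} and Lemma~\ref{match}(b), almost all $v\in L^*$ therefore have $\cov(v)\ge k-o(k)$. Now Lemma~\ref{embed}(ii), together with \eqref{ui} and \eqref{good}, gives
\begin{equation}\label{indep}
e(G[L^*])=o(kn).
\end{equation}

First suppose that $\Delta=o(n)$. Then $e(L,S)\ge(k-o(k))|L|$. Each shrub contains at least $\kappa(F)-\lambda(F)-\ex(F)$ leaves of $T$, so one colour class of $T$ contains $\Omega(k)$ leaves. Delete them, leaving $a$ vertices in this class and $b$ in the other. Then $a+b\le k-\Omega(k)$, and so $e(L,S)>a|L|+b|S|$. Lemma~\ref{bip} embeds the remaining tree with the neighbours of the deleted leaves in $L$. Thus $T\subseteq G$.

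Now suppose that $\Delta=\Omega(n)$. By \eqref{cut} and \eqref{indep}, for almost all $a\in L_1$, nearly all of $N_a$ lies in $S_1\cup L_0$. This set is saturated and spans no edge of positive weight. So $\mat(a)\ge k-o(k)$. Moreover,
\[
e(L_1\sm H,L_0)\ge k|L_1|-k|S_1|-o(kn)\ge k\Delta-o(kn).
\]
By \eqref{bad}, $\Omega(kn)$ of these edges have a good end in $L_0$. In view of \eqref{ui} and \eqref{good}, this contradicts Lemma~\ref{embed}(iii). Case~1 is complete.

\subsection{Finding a block}\label{secblock}

From now on we are in Case~2 or~3. A \emph{block} is a set $C=X_0\cup W_0$ of size $k+o(k)$, with $X_0\subseteq L$ and $W_0\subseteq S$, such that $|X_0|\ge t-o(k)$, the sets $X_0$ and $C$ are well joined, and only $o(k^2)$ edges leave $C$.

Suppose that $|N|=k$, that $N\cap L$ has size at least $t-o(k)$ and is nearly complete to $N$, and that $N\cap S$ sends $o(k^2)$ edges out of $N$. By \eqref{exact}, nearly all of $N\cap L$ has degree exactly $k$. So discarding $o(k)$ vertices from $N$ leaves a block. We then say that $N$ \emph{yields} a block.

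We first show that near-covers cannot be very small.

\begin{lemma}\label{expand}
Assume Case~3, and let $J$ be $G$ or $\Gamma$. Let $N$ be a set of at most $k$ non-low vertices of $J$. Suppose that nearly all of $N\cap L$ have degree at least $0.7k$ in $J$. Then every near-cover $(Z,K)$ of $N$ in $J$ has size at least $0.64|N|-o(k)$.
\end{lemma}
\begin{proof}
If some vertex of $N\cap L\sm Z$ is typical, then $|Z|+|K|\ge0.7k-o(k)$. Otherwise let $I:=N\cap S\sm(Z\cup K)$, so that $|N|\le|Z|+|K|+|I|+o(k)$. Nearly all $s\in I$ have $o(k)$ neighbours outside $Z$, and hence satisfy $g(d_{L\sm Z}(s))\le\eta+o(1)$. Applying \eqref{min} to $Z\cap L$ gives $(1-\eta)|I|\le2|Z|+o(k)$. So $|N|\le1.55(2|Z|+|K|)+o(k)$.
\end{proof}

In Case~3, apply this in $\Gamma$ to the non-low vertices of $N_v\sm H$. By \eqref{low}, \eqref{seven} and Lemma~\ref{match}(a), almost all $v\in L$ have $\capa(v)+2h(v)\ge0.6k$. So, in both cases, Lemma~\ref{huge} shows that $H$ meets only $o(kn)$ edges. Thus \eqref{ui} holds for all sets of $o(n)$ vertices.

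The neighbours of $H$ have degree $k$. So for almost all $v$, the set $N_v$ has $o(k)$ vertices in $H$, and its other vertices send $o(k^2)$ edges to $H$. Adding $N_v\cap H$ to the set $Z$ from Lemma~\ref{match}(a), we see that
\begin{equation}\label{capcover}
\text{for almost all $v$, the set $N_v$ has a near-cover in $G$ of size}\le\capa(v)+o(k).
\end{equation}
All near-covers below are in $G$.

\medskip

For $v\in L$ put
\[
\varphi(v):=1-g(d_L(v))+\sum_{w\in N_v}\frac{g(d_L(w))}{d_L(w)},\qquad f(v):=\sum_{w\in N_v}\min\{d_L(w),k\}.
\]
Since $\Psi(L)\ge0$,
\begin{equation}\label{avg}
\sum_{v\in L}\varphi(v)\le|L|+\sum_{s\in S}g(d(s))\le2|L|.
\end{equation}
For a vertex $w$ with $d:=d_L(w)\ge1$, let $\zeta(w):=t^2g(d)/d-\max\{k-d,0\}$. Then
\begin{equation}\label{zeta}
\zeta(w)\ge0,\qquad\text{and}\qquad\zeta(w)\ge(t-d)^2/k\ \text{ if }d\le k.
\end{equation}
Indeed, if $d\le k$ and $g(d)=1$ then $\zeta(w)=(t-d)^2/d$, and if $g(d)<1$ then $g(d)/d\ge1/(\eta^2k)$. The definitions give
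\begin{equation}\label{ident}
f(v)-\sum_{w\in N_v}\zeta(w)=kt+t^2\big(2-\varphi(v)\big)+t^2\big(1-g(d_L(v))\big).
\end{equation}
Counting the edges at $N_v\cap S$ from their other ends, we also have
\begin{equation}\label{contrib}
f(v)=\sum_{u\in N_v\cap L}\big(\min\{d_L(u),k\}+d_{N_v\cap S}(u)\big)+e(N_v\cap S,L\sm N_v).
\end{equation}
By \eqref{exact}, each term of this sum is at most $k$.

Call $v\in L$ \emph{tight} if $|N_v\cap L|=t+o(k)$, the sets $N_v\cap L$ and $N_v\cap S$ are nearly complete to each other, and nearly all $w\in N_v$ have $d_L(w)=t+o(k)$. A tight vertex has $\varphi(v)\ge2-o(1)$.

\begin{lemma}\label{local}
Let $v\in L$ satisfy $\varphi(v)\le2+o(1)$, and let $N:=N_v$ have a near-cover $(Z,K)$ of size at most $k+o(k)$. Then $v$ is tight, or $G$ has a block with $|X_0|\ge t+\Omega(k)$.
\end{lemma}
\begin{proof}
By \eqref{ident}, $f(v)\ge kt-o(k^2)$.

First suppose that some vertex of $N\cap L\sm Z$ is typical. Then $|Z|+|K|\ge k-o(k)$, so $|Z|=o(k)$ and $|K|=k+o(k)$. Typical vertices of $N\sm(Z\cup K)$ thus have degree $o(k)$. There are only $o(k)$ of them, as $\varphi(v)\le3$ and $g(d)\ge\theta$ for $d\ge1$. So $N$ and $K$ differ in $o(k)$ vertices, and nearly all $w\in N$ have $o(k)$ neighbours outside $N$. It follows that $N\cap L$ is nearly complete to $N$, and that nearly all $w\in N$ have $d_L(w)=|N\cap L|+o(k)$. The bound on $f(v)$ gives $|N\cap L|\ge t-o(k)$. So $N$ yields a block, and $v$ is tight unless $|N\cap L|\ge t+\Omega(k)$.

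Now suppose that nearly all of $N\cap L$ lies in $Z$. At most $|K|^2/4$ edges join $K\cap S$ to $K\cap L$. So \eqref{contrib} gives
\[
kt-o(k^2)\le f(v)\le k|Z\cap N|+|N\cap S|\,|Z\sm N|+|K|^2/4+o(k^2).
\]
The right side is at most $kt-k|K|/4+o(k^2)$. Hence $|K|=o(k)$, $|Z|=t+o(k)$ and $f(v)=kt+o(k^2)$. By \eqref{ident}, we get $\sum_{w\in N}\zeta(w)=o(k^2)$ and $g(d_L(v))=1-o(1)$. As $\theta<1$, the latter implies $|N\cap L|=\Omega(k)$. The displayed inequality then forces $|Z\sm N|=o(k)$.

So $N\sm Z$ has size $t+o(k)$, and nearly all of it lies in $S$. By \eqref{zeta}, nearly all of these vertices have degree $t+o(k)$. The typical ones among them are adjacent to nearly all of $Z$. Therefore nearly all vertices of $Z$ lie in $L$ and have degree exactly $k$. Applying \eqref{zeta} to them as well shows that $v$ is tight.
\end{proof}

\begin{lemma}\label{block}
The graph $G$ contains a block.
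\end{lemma}
\begin{proof}
Suppose not. If $d_L(b)\ge t-o(k)$, then every near-cover $(Z,K)$ of $N_b$ has size at least $k-o(k)$. Indeed, either $Z$ contains nearly all of $N_b\cap L$, or a typical vertex of $L$ shows that $|Z|+|K|\ge k-o(k)$. By \eqref{capcover}, almost all such $b$ have $\capa(b)\ge k-o(k)$.

Suppose that $\Omega(n)$ vertices $a\in L\sm H$ have $\varphi(a)\le2+o(1)$ and $\capa(a)\ge k+\Omega(k)$. By \eqref{ident}, the average of $\min\{d_L(b),k\}$ over the pairs $(a,b)$ with $b\in N_a$ is at least $t-o(k)$. So either a positive proportion of these pairs have $d_L(b)\ge t$, or all but $o(kn)$ of them have $d_L(b)\ge t-o(k)$. By \eqref{ui}, both alternatives contradict Lemma~\ref{embed}(i).

By \eqref{capcover} and Lemma~\ref{local}, almost all $v\in L$ with $\varphi(v)\le2+o(1)$ are therefore tight. In particular $\sum_{v\in L}\max\{0,2-\varphi(v)\}=o(n)$. By \eqref{avg}, almost all $v\in L$ have $\varphi(v)\le2+o(1)$. So almost all of $L$ is tight.

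By \eqref{ui}, there is a tight $v$ such that nearly all $u\in N_v\cap L$ are tight. Nearly all of these $u$ are adjacent to nearly all of $N_v\cap S$. For such a $u$, choose $s\in N_u\cap N_v\cap S$ that has degree $t+o(k)$ and is adjacent to nearly all of both $N_u\cap L$ and $N_v\cap L$. Then these two sets differ in $o(k)$ vertices. So $N_v\cap L$ is nearly complete to $N_v$, and $N_v$ yields a block.
\end{proof}

\subsection{The embedding in Case 2}\label{case2}

Let $C=X_0\cup W_0$ be a block. Let $Q$ be the graph that \eqref{core} gives for $G^\circ-C$. Let $X$ be the set of vertices of $L$ with at least $0.9k$ neighbours in $C$. Then $X\supseteq X_0$ and $|X\sm X_0|=o(k)$. Each vertex of $L\sm X$ has $\Omega(k)$ neighbours in~$Q$.

An \emph{exit} is a path $xz$ or $xsz$ with $x\in X$, $s\in S$ and $z\in L\sm X$. A \emph{cherry} is a path $xsx'$ with $x,x'\in X_0$ and $s\in S\sm W_0$.

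\begin{claim}\label{exits}
There are $j=o(k)$ exits and $j'=o(k)$ cherries, all vertex-disjoint, such that
\[
2|X|\ge k+1-5j\qquad\text{and}\qquad|X|+|W_0\sm J|+j'\ge k-2j,
\]
where $J$ is the vertex set of the exits.
\end{claim}
\begin{proof}
If there are $\max\{k+1-2|X_0|,\,k-|C|,\,1\}$ disjoint exits, take that many, and no cherries. Otherwise take a maximal family of disjoint exits. Split the neighbours of $X\sm J$ in $S\sm J$ into the set $W'$ of low vertices and the set $W$ of the others. Note that $W\supseteq W_0\sm J$. By maximality, no vertex of $(X\sm J)\cup W\cup W'$ has a neighbour in $L\sm(X\cup J)$. So \eqref{min} with $Z=X\cup(J\cap L)$ gives
\begin{equation}\label{wcount}
|W|+(1-\eta)|W'|\le|X|+3j.
\end{equation}
Each vertex of $X\sm J$ has at least $e:=k+1-|X|-|W|-2j$ neighbours in $W'$, and $e\le o(k)$. As the vertices of $W'$ are low, $|W'|\ge2e$. So \eqref{wcount} yields $|W|+e\le|X|+3j$, which is the first inequality.

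Take a maximal family of disjoint cherries that avoid $J$ and have their middle vertex in $W'$. Suppose it has at most $e-2$ members. Then nearly all vertices of $X_0$ have two neighbours in $W'$ outside the family, and by maximality these neighbours are all distinct. This contradicts \eqref{wcount}. So we can keep $\max\{e-1,0\}$ of these cherries.

Each vertex of $W\sm W_0$ has at least $\beta k-o(k)$ neighbours in $X_0$. So there are $o(k)$ such vertices, and we can greedily make each the middle of another cherry. Now $|W_0\sm J|+j'\ge|W|+e-1$, which is the second inequality.
\end{proof}

Let $T_1,T_2$ be the colour classes of $T$, with $|T_1|\le|T_2|$. As $T$ has $o(k)$ leaves, nearly all its vertices lie in disjoint \emph{segments}, that is, paths of $30$ vertices of degree~$2$. Root $T$ at a leaf.

If $j=0$, obtain $T'$ by deleting a leaf in $T_2$. Such a leaf exists, since $2|T_2|>k$. If $j\ge1$, choose $j$ segments so that every segment below a chosen one is chosen too. In each topmost chosen segment, mark whichever of the fifth and sixth vertex from the top lies in $T_1$. Obtain $T'$ by deleting everything below the marked vertices. This removes at most $j$ pendant subtrees. Together they have $o(k)$ vertices, at least $12j$ of them in each colour class. In both situations, Claim~\ref{exits} gives $|T_1\cap V(T')|\le|X|$ and $|T'|\le k-2j$.

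Choose $X'\subseteq X$ of size $|T_1\cap V(T')|=t+o(k)$, containing $X\sm X_0$, the set $X\cap J$, and the ends of the cherries. Let $Y'$ consist of $C\sm(X'\cup J)$ and the middles of the cherries. By Claim~\ref{exits}, $|X'|+|Y'|\ge|T'|$. The sets $X'\cap C$ and $Y'\cap C$ are well joined, and each vertex of $X'$ has at least $0.3k$ neighbours in $Y'\cap C$. We embed $T'$ with $T_1$ going to $X'$ and $T_2$ to $Y'$.

Map each marked vertex to the first vertex of an exit of its own, and its parent to a neighbour in $Y'\cap C$. Extend the unused vertices of $X'\sm C$ to disjoint paths on three vertices, with unused ends in $Y'\cap C$. To each of these paths, and to each cherry, map three consecutive vertices of the right colours from the middle of a separate segment. This uses $o(k)$ segments, and all of $(X'\cup Y')\sm C$.

In every other segment of $T'$, reserve the tenth and the thirteenth vertex. Embed the remaining unreserved vertices greedily from the top. When its turn comes, such a vertex has at most two embedded neighbours, with images in $C$, and $\Omega(k)$ vertices on its side are free.

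Finally consider the $\Omega(k)$ reserved vertices of one colour. Each of them can be mapped to nearly all free vertices of its side. Their neighbourhoods are disjoint, so each free vertex can receive nearly all of them. Hall's theorem completes the embedding of $T'$.

If $j=0$, the deleted leaf has its neighbour in $L$ and can be added. Otherwise embed each deleted subtree along its exit and then greedily in $Q$, where only $o(k)$ vertices have to be avoided. So $T\subseteq G$, and Case~2 is complete.

\subsection{The embedding in Case 3}\label{case3}

First suppose that a largest matching of $T$ has at most $t-\Omega(k)$ edges. By K\"onig's theorem, $T$ has a vertex cover of this size, and we may take it to contain no leaf. Root $T$ in the cover. Each non-leaf outside the cover has a child in it, so there are at most $t-\Omega(k)$ such non-leaves. Take a block $C$. We greedily embed the cover in a subset of $X_0$ of size $t+o(k)$, and the other non-leaves in the rest of $C$. Postponing all leaves, we get $T\subseteq G$.

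So we may assume that some matching covers nearly all of $T$. We shall use the following consequences without further mention. Nearly all leaves have distinct neighbours. If $O(1)$ vertices are deleted from $T$, then the components $F$ satisfy $\sum(\kappa(F)-\lambda(F))=o(k)$. In particular, only $o(k)$ of them are single vertices.

We need two more embedding lemmas. The first embeds small trees at a single vertex, where no averaging over $G$ is available.

\begin{lemma}\label{single}
Let $N,U_0$ be disjoint vertex sets with $|N|\le k$, $|U_0|\le2k$ and $e(N,U_0)=o(k^2)$. Let $\mathcal F$ be a family of rooted trees, each of order $o(k)$, with at most $k$ vertices in total. Suppose they cannot be embedded disjointly in $G-U_0$ with their roots in $N$. Then $N$ has a near-cover of size at most $2\sum_{F\in\mathcal F}\kappa(F)+o(k)$.
\end{lemma}
\begin{proof}
Put $\mu:=\sum\kappa(F)$, and fix a small $\eps>0$. It suffices to find, for large $k$, a pair of size at most $2\mu+5\eps k$ that covers all but $5\eps k^2$ edges at $N$.

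Let $G_\eps$ be $G$ without its vertices of degree less than $\eps^2k$. By \eqref{low}, it has minimum degree at least $\eps^2k$, and the vertices of $L$ have degree at least $0.9k$ in it. It misses at most $2\eps k^2$ edges at $N$. We work in $G_\eps$, and replace $N$ by $N\cap V(G_\eps)$.

Let $s=o(k)$ bound the orders of the trees, and put $\Lambda:=5/\eps^2$. Given a set $U$ with $|U|\le4k$, repeatedly delete vertices of current degree less than $s$ from $G_\eps-U$. Call the result $Q_U$. We claim that fewer than $\Lambda k$ vertices of $G_\eps$ lie outside $Q_U$. If not, let $D$ consist of the first $(\Lambda-4)k$ deleted vertices. All but $o(k^2)$ edges at $D$ end in $U$. By \eqref{exact} and Lemma~\ref{bip}, respectively,
\begin{align*}
\eps^2k|D\cap S|&\le4k^2+o(k^2),\\
0.9k|D\cap L|&\le0.6k(|D\cap L|+4k)+o(k^2).
\end{align*}
So $|D|\le(4/\eps^2+9)k$, a contradiction.

Let $N'$ be the set of vertices of $N$ of degree at most $2\Lambda k$. Let $Y$ consist of $N$ and all vertices outside $U_0$ with at least $\eps^2k/(2\Lambda)$ neighbours in $N'$. Then $|Y|=O(k)$. Let $R$ consist of $N\sm N'$ and the vertices of $N'$ with at least $\eps k$ neighbours outside $Y\cup U_0$. For each $U$ as above, all but $\eps k$ vertices of $R$ have at least $\eps k/2$ neighbours in $Q_U$. This is clear for the vertices of $N\sm N'$. For the others, note that $N'$ sends at most $\eps^2k^2/2$ edges to vertices outside $Y\cup U_0\cup V(Q_U)$.

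Apply Lemma~\ref{reg} to the graph $J$ on $Y\sm R$ formed by the edges that meet $N\sm R$. We obtain a number $\nu$ and a pair $(Z,K)$. The pair $(Z\cup R,K)$ covers all but $5\eps k^2$ edges of $G$ at the original set $N$. So we are done unless $\nu+|R|>\mu+2\eps k$.

In that case, embed in $J$ a maximal subfamily with $\sum\kappa(F)\le\nu$. If any trees remain, there are at most $\mu-\nu+s<|R|-\eps k$ of them. We add them one at a time. Let $U$ consist of $U_0$, $R$ and the used vertices. Map the root to an unused vertex of $R$ with $\eps k/2$ neighbours in $Q_U$, and continue greedily in $Q_U$. This embeds all of $\mathcal F$, contrary to our assumption.
\end{proof}

A \emph{splitting} of $T$ at a vertex $r$ is a partition of $V(T)\sm\{r\}$ into a set $T_X$ of size at most $\lceil t\rceil$ and an independent set $T_W$, with the following property. Each part contains $ck/10$ leaves whose neighbours are distinct and lie in the other part.

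Splittings exist at every vertex. To see this, let $r_0$ be a \emph{leaf-centroid}, that is, a vertex such that no component of $T-r_0$ contains more than half of the leaves. Divide these components into two groups, each with at least $ck/3-1$ leaves. Two-colour the components properly with $T_X$ and $T_W$, so that $T_X$ gets at least half of the leaves of the first group, and $T_W$ at least half of those of the second. We may still exchange the two colours. This gives a splitting at $r_0$ in which $T_X$ is independent and $|T_X|\le\lfloor t\rfloor$. For $r\ne r_0$, remove $r$, let $T_X$ be the smaller colour, and add $r_0$ to it. Then $|T_X|\le1+\lfloor(k-1)/2\rfloor=\lceil t\rceil$.

\begin{lemma}\label{fill}
Let $(T_X,T_W)$ be a splitting at $r$. Let $X_0\subseteq L$ and $W_0$ be disjoint, well joined sets of size $t+o(k)$. If $T_X$ is not independent, assume that $X_0$ is well joined to itself. Let $Q\subseteq G-X_0-W_0$ be a graph, possibly empty, with all degrees at least $\eta^5k$. Suppose the following four objects are vertex-disjoint:
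\begin{itemize}
\item a vertex $v\notin W_0$ with at most $4\eta k$ non-neighbours in $X_0\cup W_0$;
\item a set $X^*\supseteq X_0$ of size $t+o(k)$, disjoint from $W_0$, each of whose vertices has at least $k/100$ neighbours in $W_0$;
\item a set $R$ of neighbours of $v$, each with at least $\eta^5k$ neighbours in $Q$, where $R=\emptyset$ unless $\Omega(k)$ vertices of $T-r$ lie in components of order $o(k)$;
\item a matching $E$, each edge of which has an \emph{inner end} that is adjacent to $v$ and to all but $\eta k$ vertices of $X_0$.
\end{itemize}
Then $|X^*|+|R|+|E|/2<|T_X|$.
\end{lemma}
\begin{proof}
Suppose not. As $|T_X|-|X^*|\le o(k)$, we may shrink $R$ and $E$ to size $o(k)$. Remove their vertices from $W_0$. We root $T$ at $r$ and map $r$ to $v$.

If $R\ne\emptyset$, consider the components of $T-r$ of order $o(k)$ that have at least a third of their vertices in $T_X$. Since $T_W$ is independent, their total order is $\Omega(k)$. Pick such components until they contain at least $|R|$ vertices of $T_X$. We pick at most $|R|$ components, of total order $o(k)$. Map their roots to $R$, and their other vertices greedily into $Q$, avoiding the four objects.

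In the rest of $T$, choose a set $P\subseteq T_W$ of $ck/20$ vertices, each with a leaf child in $T_X$. Reserve one such leaf for each. Postpone all leaves in $T_W$ whose parent is in $T_X$. There are at least $ck/10-o(k)$ of these.

Form $W^*$ by taking each neighbour of $v$ in $W_0$ independently with probability $c/20$. By Chernoff's bound, we may assume that $|W^*|\le ck/40+o(k)$ and that each vertex of $X^*$ has $\Omega(k)$ neighbours in $W^*$. Let $X_1$ be the set of vertices of $X_0$ adjacent to at least half of the inner ends. Then $|X_0\sm X_1|\le2\eta k$.

Embed all vertices that are neither reserved nor postponed, greedily from the top. Vertices of $T_X$ go to $X_1$, and those of $T_W\sm P$ go to $W_0\sm W^*$. A vertex of $P$ goes to an inner end if possible, otherwise to $W^*$ if possible, and otherwise to $W_0\sm W^*$. We never get stuck, because $|T_X|,|T_W|\le t+o(k)$, and so $X_1$ and $W_0\sm W^*$ each keep at least $ck/30>4\eta k$ free vertices.

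Since $|P|>|W^*|+|E|$, some vertex of $P$ takes the third option. Its parent was mapped to $X_1\cup\{v\}$. So at least half of the inner ends, and nearly all of $W^*$, are images of vertices of $P$.

If the parent of a reserved leaf sits on an inner end, map the leaf to the other end of that edge. At most $|P|-|E|/2$ reserved leaves remain. The number of free vertices of $X^*$ is at least $|X^*|-(|T_X|-|R|-|P|)\ge|P|-|E|/2$. Each remaining leaf can be mapped to nearly all of these vertices. Each of these vertices can receive $\Omega(k)$ of the leaves, thanks to its neighbours in $W^*$. By Hall's theorem all reserved leaves can be embedded. Hence $T\subseteq G$, a contradiction.
\end{proof}

As a first consequence,
\begin{equation}\label{half}
\text{every block has }|X_0|<t+1.
\end{equation}
Otherwise take a vertex $v$ and $\lfloor t\rfloor$ further vertices of $X_0$. Apply Lemma~\ref{fill} at a leaf-centroid, with these $\lfloor t\rfloor$ vertices as both $X_0$ and $X^*$, the rest of $C\sm\{v\}$ as $W_0$, and $Q,R,E$ empty. This gives a contradiction.

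We now distinguish the two possibilities for a centroid from Section~\ref{part}.

\paragraph{All components at the centroid have order $o(k)$.}
The centroid $r$ is then a leaf-centroid. So there is a splitting at $r$ with $T_X$ independent and $|T_X|\le\lfloor t\rfloor$.

By \eqref{avg}, some $v\in L$ has $\varphi(v)\le2$. Apply Lemma~\ref{single} to $N:=N_v$, to $U_0=\{v\}$, and to the components of $T-r$. It shows that $N$ has a near-cover of size at most $k+o(k)$. By Lemma~\ref{local} and \eqref{half}, the vertex $v$ is tight.

Choose well joined sets $X_0\subseteq N\cap L$ and $W_0\subseteq N\cap S$ of size $t+o(k)$, all of whose vertices $w$ have $d_L(w)=t+o(k)$. The vertices of $X_0$ have degree exactly $k$. Hence $e(X_0,S\sm W_0)$ and $e(W_0,L\sm X_0)$ are $o(k^2)$. Also, each vertex of $L$ has at least $0.4k$ neighbours in $G^\circ-X_0$. So \eqref{core} applies to $G^\circ-X_0-W_0$, and gives a graph $Q$.

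Let $X^*$ be the set of vertices of $L\sm\{v\}$ with at least $k/100$ neighbours in $W_0$. Then $|X^*\sm X_0|=o(k)$. Let $R$ be the set of vertices of $N\sm X^*$ with at least $\eta^5k$ neighbours in $Q$. Then $N\cap L\subseteq X^*\cup R$. By Lemma~\ref{fill} with $E=\emptyset$,
\[
j:=\lfloor t\rfloor-|X^*|-|R|\ge1.
\]

Let $E_1$ be the set of edges between $N\cap S\sm R$ and $L\sm(X^*\cup R\cup\{v\})$. In \eqref{contrib}, each vertex of $X^*\cup R$ accounts for at most $k$, and $v$ accounts for $|N\cap S|$. Together with \eqref{ident}, this gives
\[
|E_1|-\sum_{w\in N}\zeta(w)\ge kj-|N\cap S|\ge0.49kj.
\]
Each $s\in N\cap S\sm R$ has at most $2\eta^5k$ neighbours outside $X_0$. If it has more than $\eta k$ non-neighbours in $X_0$, then $d(s)\le t-\eta k/2$, and so $\zeta(s)\ge\eta^2k/4>2\eta^5k$ by \eqref{zeta}. Thus at least $0.49kj$ edges of $E_1$ remain after we discard the edges at such vertices $s$.

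Each vertex of $L$ meets at most $k/100+o(k)$ edges of $E_1$, and each vertex of $S$ meets at most $2\eta^5k$. So the remaining edges contain a matching $E$ of size $2j$. Taking the ends in $S$ as inner ends, we obtain a contradiction to Lemma~\ref{fill}.

\paragraph{Some component at the centroid has order at least $ck$.}
Then an edge divides $T$ into two parts, each of order at least $ck$. So the maximum degree of $T$ is at most $t-ck/2+o(k)$. Inside the smaller part, take a minimal pendant subtree of $T$ with more than $\eta^5k/2$ vertices. Using either this subtree or its largest branch, we find a pendant subtree $T_r$, with root $r$ and order $\Omega(k)$, such that
\begin{enumerate}[(a)]
\item $|T_r|\le\eta^5k/2$, or
\item $|T_r|\le(k+1)/2$, and all components of $T_r-r$ have order $o(k)$.
\end{enumerate}
Let $r'$ be the neighbour of $r$ outside $T_r$.

Let $C=X_0\cup W_0$ be a block. By \eqref{half}, both of its parts have size $t+o(k)$. Put
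\[
X:=\{u\in L:d_C(u)\ge(1-3\eta)k\},\qquad W:=\{s\in S:d_X(s)\ge(1-3\eta)|X|\}.
\]
These sets arise from $X_0$ and $W_0$ by adding $o(k)$ vertices. Each of their vertices has at most $4\eta k$ non-neighbours in $X_0$. Let $Q$ be the graph that \eqref{core} gives for $G^\circ-X-W$. Each vertex of $L\sm X$ has at least $\eta k$ neighbours in $Q$. Call $s\in S\sm W$ \emph{outer} if it has at least $\eta^5k$ neighbours in $Q$.

\begin{claim}\label{noexit}
No edge joins $X\cup W$ to $L\sm X$. If (a) holds, then no edge joins $X$ to an outer vertex.
\end{claim}
\begin{proof}
Let $uz$ be such an edge, with $u\in X\cup W$. Map $r'$ to $u$ and $r$ to $z$. It suffices to embed $\Omega(k)$ vertices, forming whole components of $T_r-r$, outside $C$, and to map all other neighbours of $r$ and $r'$ into $C$. Indeed, the remaining components of $T-r-r'$ can then be completed greedily, alternating between $X_0$ and $W_0$. They need at most $t-\Omega(k)$ vertices on either side.

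In (a), embed $T_r-r$ greedily in $Q$, and map the other neighbours of $r'$ into $X_0$. The bound on the maximum degree of $T$ leaves enough room for them.

In (b) we have $z\in L\sm X$. Put $i:=d_C(z)$ and $N:=N_z\cap V(Q)$. Then $|N|\ge k-i-\eta k-o(k)\ge\eta k$. Take a maximal family of components of $T_r-r$ with total order at most $0.6|N|$. This total order is $\Omega(k)$. By Lemmas~\ref{expand} and~\ref{single}, with $U_0=C\cup\{u,z\}$, the family can be embedded outside $U_0$ with its roots in $N$.

If some components of $T_r-r$ are left, then their total order is at most $t-0.6|N|+o(k)\le0.6i-0.09k$. So there are at most $0.3i-0.04k$ of them. If none is left, or if $z$ has at least $0.3k$ neighbours in $W_0$, then map their roots into $W_0$, and treat $r'$ as in (a).

Otherwise $i\le0.8k+o(k)$, and we have embedded at least $0.11k$ vertices outside $C$. So $r$ and $r'$ together have at most $0.45k$ unembedded neighbours. Map those of $r$ into whichever of $X_0,W_0$ contains at least $i/2$ neighbours of $z$. There is still room in $X_0$ for those of $r'$. In each case $T\subseteq G$, a contradiction.
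\end{proof}

We claim that every vertex $s\in S$ that is not outer satisfies
\[
g(d(s))-g(d_{L\sm X}(s))\ge d_X(s)/|X|.
\]
For $s\in W$, the left side is $1$ by Claim~\ref{noexit}. For $s\notin W$, the number $d:=d_{L\sm X}(s)$ is at most $2\eta^5k$, so $g(d)\le2\eta$. The concave function $y\mapsto g(d+y)-g(d)$ vanishes at $0$, and is at least $1-2\eta$ at $y=(1-3\eta)|X|$. Since $d_X(s)<(1-3\eta)|X|$, the inequality follows.

Now apply \eqref{min} with $Z=X$. By Claim~\ref{noexit}, its middle term is $|X|$. So $X$ sends at most $|X|^2$ edges to vertices of $S$ that are not outer. Each vertex of $X$ has at least $k+1-|X|$ neighbours in $S$. Hence some $v\in X$ has at least $k+1-2|X|$ outer neighbours.

We apply Lemma~\ref{fill} to this $v$, with $X_0\sm\{v\}$ in place of $X_0$, with $X^*:=X\sm\{v\}$ and with $E=\emptyset$. If $2|X|\ge k+1$, then $|X^*|\ge\lfloor t\rfloor$, and the splitting at a leaf-centroid gives a contradiction with $R=\emptyset$. Otherwise $v$ has an outer neighbour, so (b) holds by Claim~\ref{noexit}. Let $R$ be the set of outer neighbours of $v$, and take a splitting at $r$. Then
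\[
|X^*|+|R|\ge k-|X|\ge\lceil t\rceil\ge|T_X|,
\]
which again contradicts Lemma~\ref{fill}. This completes Case~3, and with it the proof of Theorem~\ref{main}.\qed

\section{Applications and remaining cases}\label{last}

Colour the edges of $K_{k+\ell}$ red and blue. Every vertex has $k$ red edges or $\ell$ blue edges, and one of these alternatives holds for half of the vertices. So for $k,\ell\ge k_0$, Theorem~\ref{main} yields all trees with $k$ edges in red, or all trees with $\ell$ edges in blue. This is the exact form of the Ramsey bound obtained asymptotically in~\cite{PS}. It is not new, as it also follows from the Erd\H os--S\'os theorem~\cite{RS,Wood}.

Our proof passes to subsequences and gives no explicit value of $k_0$. It does not settle Conjecture~\ref{conj} for $k<k_0$.

\end{document}
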